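\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,enumerate,mathrsfs,microtype,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\mE}{\mathscr{E}}
\newcommand{\mI}{\mathscr{I}}
\newcommand{\mJ}{\mathscr{J}}
\newcommand{\mM}{\mathscr{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\s}{\subseteq}
\newcommand{\idd}{\mathrm{id}}
\newcommand{\clspan}{\overline{\mathrm{span}}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Centres of injective envelopes and the intersection property]{Centres of injective envelopes and a characterization of the intersection property}
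\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the intersection property for an arbitrary action of a discrete group $G$ on a unital $C^*$-algebra $A$. We first prove the identity $Z(I_G(A))=I_G(Z(I(A)))$ for the centre of the equivariant injective envelope, which answers a question of Bryder. We then give necessary and sufficient conditions for the intersection property, both in terms of projective representations of amenable subgroups of $G$ and in terms of the irreducible representations of $A$. Finally, we construct a finitely generated amenable group with a simple twisted group $C^*$-algebra that has more than one tracial state. This answers a question of B\'edos and Omland, and it shows that the intersection property does not force uniqueness of pseudo-expectations.
\end{abstract}

\maketitle

\section{Introduction}

Hamana \cite{hamana1979,hamana1985} associated two injective $C^*$-algebras to an action of a discrete group $G$ on a unital $C^*$-algebra $A$: the injective envelope $I(A)$ and the $G$-injective envelope $I_G(A)$. Since the work of Kalantar and Kennedy \cite{kk} on $C^*$-simplicity, these have been the main tools for deciding whether the action has the \emph{intersection property}, that is, whether $\{0\}$ is the only ideal of the reduced crossed product $A\rtimes_r G$ that meets $A$ trivially.

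For commutative $A$, Kawabe \cite{kawabe} showed that the property holds exactly when $G$ acts freely on the spectrum of $I_G(A)$. For general $A$, Bryder \cite[Theorem~3.2]{bryder} showed that it holds for $A$ if and only if it holds for $I_G(A)$. He also constructed an embedding of $I_G(Z(I(A)))$ into the centre $Z(I_G(A))$ and left open whether equality holds \cite[Theorem~4.6 and Section~1]{bryder}. From the embedding he deduced that the intersection property for $Z(I(A))$ implies the one for $A$ \cite[Theorem~4.9]{bryder}.

Conditions that are necessary as well as sufficient have since been found under additional hypotheses. Kennedy and Schafhauser \cite{ks} assume that a cohomological obstruction vanishes. Geffen and Ursu \cite{gu} treat FC-groups and minimal actions of FC-hypercentral groups. Kennedy, Kroell and Sehnem \cite{kks} treat all actions of FC-hypercentral groups, and they state the general case as their Problem~2. In this paper nothing is assumed about the group, the action or the obstruction.

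In Theorem~\ref{centre} we answer Bryder's question by proving that
\[Z(I_G(A))=I_G(Z(I(A))).\]
In Theorem~\ref{inner} we determine where a group element acts on $I_G(A)$ by an inner automorphism. Each point $x$ in the spectrum $X$ of the above algebra then carries an amenable group $H_x$ and a $2$-cocycle $\sigma_x$ on it. The irreducible $\sigma_x$-representations of the groups $H_x$ form a $G$-space $\Omega$ over $X$. Theorem~\ref{main} states that the action on $A$ has the intersection property if and only if no proper closed invariant subset of $\Omega$ maps onto $X$. For minimal actions it also lists the maximal ideals of $A\rtimes_r G$. Theorem~\ref{mackey} gives a second characterization, which mentions neither injective envelopes nor crossed products.

For commutative $A$ the intersection property is equivalent to uniqueness of the \emph{pseudo-expectation} of \cite{ks}, and one might hope that this simpler criterion holds in general. That would imply that a simple twisted group $C^*$-algebra has a unique tracial state, which B\'edos and Omland left open \cite[Section~2.3]{bo}. In Theorem~\ref{traces} and Corollary~\ref{nonunique} we show that both statements fail, already for amenable groups.

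The idea of passing to a twisted group algebra of inner automorphisms goes back to Montgomery and Passman \cite{mp} for prime rings and to Rieffel \cite{rieffel} for finite groups acting on $C^*$-algebras. The cocycle that we use is the obstruction of \cite{ks}. Our main new tool is an extension theorem for maps on algebras that commute with $I(A)$, Proposition~\ref{extension}.

\medskip
Throughout, $G$ is a discrete group of any cardinality and $A$ is a unital $G$-$C^*$-algebra. Subalgebras contain the unit, ideals are closed and two-sided, and \emph{$G$-simple} means having no non-trivial invariant ideal. A \emph{$G$-map} is a $G$-equivariant unital completely positive (u.c.p.) map. A map \emph{fixes} a subalgebra if it restricts to the identity on it.

\section{Preliminaries}

\subsection{Equivariant injective envelopes}
We write
\[B=I(A),\qquad D=I_G(A),\qquad Z=Z(B).\]
The following facts are due to Hamana \cite{hamana1979,hamana1985}; see also \cite[Section~2]{bryder}. There are inclusions $A\s B\s D$ of $G$-$C^*$-algebras. The algebra $D$ is \emph{$G$-injective}: $G$-maps into $D$ extend along inclusions of $G$-operator systems. It is \emph{$G$-essential}: a $G$-map on $D$ that is completely isometric on $A$ is completely isometric. It is \emph{$G$-rigid}: the only $G$-map $D\to D$ fixing $A$ is the identity. Any $G$-injective, $G$-rigid extension of $A$ is isomorphic to $D$ over $A$. The same statements without the group hold for $B$. If $R$ is an injective $C^*$-algebra, then $\ell^\infty(G,R)$ is $G$-injective under left translation.

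Both $B$ and $D$ are injective, hence $AW^*$-algebras \cite{berberian}. In particular every $b\in B$ has a \emph{central support}: a projection $p\in Z$ with $pb=b$ such that $zb=0$ implies $zp=0$ for $z\in Z$. The centre of a $G$-injective $C^*$-algebra is $G$-injective \cite[Lemma~4.1]{bryder}. We use multiplicative domains and Tomiyama's theorem as in \cite[Section~1.5]{brownozawa}.

If $Q$ is a $G$-$C^*$-algebra and $\phi\colon Q\to B$ is u.c.p., we define a $G$-map
\[\hat\phi\colon Q\to\ell^\infty(G,B),\qquad \hat\phi(y)(s)=\phi(s^{-1}y).\]
Fix a conditional expectation $e\colon D\to B$. By $G$-essentiality $\hat e$ is completely isometric, so there is a $G$-map $P\colon\ell^\infty(G,B)\to D$ with $P\circ\hat e=\idd_D$.

\begin{lemma}\label{commutant}
We have $B'\cap D=Z(D)$. In particular, $Z\s Z(D)$.
\end{lemma}
\begin{proof}
For $d\in D$ the Schwarz inequality gives
\[d^*d\leq P(\hat e(d)^*\hat e(d))\leq P(\hat e(d^*d))=d^*d.\]
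Hence $\hat e(D)$ lies in the multiplicative domain of $P$. If $d$ commutes with $B$, then $\hat e(d)$ belongs to $\ell^\infty(G,Z)$ and so is central. Therefore $dd'=P(\hat e(d)\hat e(d'))=d'd$ for all $d'\in D$.
\end{proof}

Let $X$ be the spectrum of $Z(D)$. We regard elements of $Z$ as functions on $X$. As $X$ is extremally disconnected, the fixed point set of each $g\in G$ is clopen by Frol\'ik's theorem \cite{frolik}. We denote its indicator function by $f_g\in Z(D)$. Every stabilizer $G_x$ is amenable (cf.\ \cite{bkko}), because a $G$-map $\ell^\infty(G)\to Z(D)$ followed by evaluation at $x$ is a $G_x$-invariant mean on $G$.

\subsection{Inner parts of automorphisms}
For $R=B$ or $R=D$ and $g\in G$, let
\[M_g(R)=\{r\in R\mid r\,(gb)=br\text{ for all }b\in R\}.\]
Then $sM_g(R)=M_{sgs^{-1}}(R)$. There are a projection $p_g\in Z$ and a unitary $u_g$ of $Bp_g$ such that
\[M_g(B)=Zu_g.\]
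Thus $g$ is inner on $Bp_g$ and properly outer on $B(1-p_g)$. We fix such elements, with $u_1=1$.

This decomposition is well known (see \cite[Section~2]{ks}), and we recall the reason. For $r,r'\in M_g(B)$ the products $r'r^*$ and $r^*r'$ are central. It follows that $r^*r=rr^*$ and that the polar part of $r$ lies in $M_g(B)$. Let $u_g$ be the sum of a maximal family of such partial isometries with orthogonal supports. Then $r=(ru_g^*)u_g$ for every $r\in M_g(B)$.

\subsection{Crossed products and induced representations}
We write $\lambda_g$ for the canonical unitaries of a reduced crossed product and $E$ for its canonical faithful conditional expectation. The group acts on the crossed product by conjugation with the $\lambda_g$.

A covariant representation $(\rho,U)$ of $(A,G)$ on $\cH$ is \emph{induced} from a subgroup $H$ if $\cH=\bigoplus_{sH\in G/H}U_s\cK$ for a subspace $\cK$ that is invariant under $\rho(A)$ and $U_H$. Every covariant representation of $(A,H)$ can be induced to $G$. If $H$ is amenable, the induced representation is a representation of $A\rtimes_r G$. Indeed, $\cK$ is cyclic, and its vector functionals factor through the conditional expectation of $A\rtimes_r G$ onto $A\rtimes_r H=A\rtimes H$. The same argument applies to projective representations and reduced twisted group $C^*$-algebras.

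\section{Centres of injective envelopes}

The next lemma combines Bryder's use of central supports \cite[Lemma~4.4]{bryder} with a classical principle (cf.\ Roos \cite{roos}): two commuting $C^*$-algebras admit product states if non-zero elements of them have non-zero product.

\begin{lemma}\label{independence}
Let $Q$ be a $C^*$-algebra containing $B$, and suppose that there is a jointly faithful family of conditional expectations $e_i\colon Q\to B$. Let $R$ be a $C^*$-algebra with $Z\s R\s B'\cap Q$. Then every conditional expectation $\psi\colon R\to Z$ extends to a conditional expectation $Q\to B$.
\end{lemma}
\begin{proof}
Let $\omega$ be a pure state of $B$, so that $\omega(zb)=\omega(z)\omega(b)$ for $z\in Z$ and $b\in B$. We claim that some state $\tilde\omega$ of $Q$ extends both $\omega$ and $\omega\circ\psi$.

The pairs $(\chi|_B,\chi|_R)$, where $\chi$ is a state of $Q$, form a weak$^*$ compact convex set. If the claim fails, Hahn--Banach separation and a translation by scalars give self-adjoint $b\in B$ and $r\in R$ with
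\[b+r\leq0,\qquad\omega(b)>0,\qquad\omega(\psi(r))>0.\]
As $b$ and $r$ commute, $b_+r_+=0$. Let $p$ be the central support of $b_+$. For each $i$ we have $e_i(r_+)\in Z$ and $b_+e_i(r_+)=0$, whence $e_i(pr_+)=pe_i(r_+)=0$. Since $pr_+\geq0$, joint faithfulness gives $pr_+=0$. On the other hand, $\omega(b_+)>0$ forces $\omega(p)=1$. Thus
\[\omega(\psi(r))\leq\omega(\psi(r_+))=\omega(p\psi(r_+))=\omega(\psi(pr_+))=0.\]
This contradiction proves the claim.

If $r\in R$ and $0\leq r\leq1$, then $b\mapsto\tilde\omega(br)$ is a positive functional on $B$ dominated by $\omega$, and hence a multiple of $\omega$. Therefore
\[\tilde\omega(br)=\omega(b)\,\omega(\psi(r))=\omega(b\psi(r)),\qquad b\in B,\ r\in R.\]
Since $\omega$ was an arbitrary pure state, $\|\sum_jb_j\psi(r_j)\|\leq2\|\sum_jb_jr_j\|$ for all finite sums. Hence $br\mapsto b\psi(r)$ defines a bounded linear map $\phi\colon C^*(B,R)\to B$ that fixes $B$ and extends $\psi$. It is positive, because $\omega\circ\phi$ is a state for every pure $\omega$. So $\phi$ is a projection of norm one, and it is completely positive by Tomiyama's theorem. It extends to $Q$ by injectivity of $B$.
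\end{proof}

\begin{prop}\label{extension}
Let $Q$ be a $G$-$C^*$-algebra containing $B$ equivariantly, and suppose that there is a faithful $G$-map $\Phi\colon Q\to D$ fixing $B$. Let $R$ be a $G$-invariant $C^*$-algebra with $Z\s R\s B'\cap Q$. Then every $G$-map $\psi\colon R\to Z(D)$ fixing $Z$ extends to a $G$-map $Q\to D$ fixing $B$.
\end{prop}
\begin{proof}
The maps $y\mapsto s\,e(s^{-1}\Phi(y))$, $s\in G$, are conditional expectations of $Q$ onto $B$. They are jointly faithful, since $\Phi$ is faithful and $\hat e$ is injective. By Lemma~\ref{independence}, the conditional expectation $e\circ\psi\colon R\to Z$ extends to a conditional expectation $\phi\colon Q\to B$. Now $\hat\phi=\hat e$ on $B$, and $\hat\phi=\hat e\circ\psi$ on $R$ by equivariance of $\psi$. Hence $P\circ\hat\phi$ is the required extension.
\end{proof}

\begin{theorem}\label{centre}
For every unital $G$-$C^*$-algebra $A$, the inclusion $Z(I(A))\s Z(I_G(A))$ is a $G$-injective envelope. That is,
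\[Z(I_G(A))=I_G(Z(I(A))).\]
\end{theorem}
\begin{proof}
As $Z(D)$ is $G$-injective, only $G$-rigidity has to be checked. Let $\psi\colon Z(D)\to Z(D)$ be a $G$-map fixing $Z$. Proposition~\ref{extension}, with $Q=D$, $\Phi=\idd_D$ and $R=Z(D)$, extends $\psi$ to a $G$-map $D\to D$ fixing $B$. This extension is the identity by $G$-rigidity of $D$.
\end{proof}

Recall that $A$ is prime if and only if $Z=\CC$ (see \cite[Section~2]{gu}). Recall also that $I_G(\CC)=C(\partial_FG)$, where the Furstenberg boundary $\partial_FG$ is a point if and only if $G$ is amenable \cite{kk}. We obtain the following.

\begin{cor}
If $A$ is prime, then $Z(I_G(A))=C(\partial_FG)$. Moreover, $I_G(A)$ is a factor if and only if $A$ is prime and $G$ is amenable.
\end{cor}

Kennedy and Schafhauser \cite[Section~2]{ks} showed that the largest central projection of $D$ on which $g$ is inner lies below $p_g$. We now show that it equals $f_gp_g$.

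\begin{theorem}\label{inner}
For every $g\in G$ we have $M_g(D)=Z(D)f_gu_g$.
\end{theorem}
\begin{proof}
Let $d\in M_g(D)$. For $s\in G$ the element $e(s^{-1}d)$ lies in $M_{s^{-1}gs}(B)$, so it is supported on $s^{-1}p_g$. Thus $\hat e(d(1-p_g))=0$ and $d=dp_g$. The element $z=du_g^*$ commutes with $B$, so $z\in Z(D)$ by Lemma~\ref{commutant}, and $d=zu_g$. For $w\in Z(D)$ we have $d(gw-w)=0$ and hence $z(gw-w)=0$. So $z$ vanishes at every point moved by $g$, that is, $z=zf_g$.

It remains to show that $v=f_gu_g$ belongs to $M_g(D)$. Let $B_1=C^*(B,Z(D))$ and let $\pi\colon B_1\to\BB(\cH_\pi)$ be an irreducible representation. On $Z(D)$ it is evaluation at some $x\in X$. Put $H=\{h\in G_x\mid p_h(x)=1\}$. This is a subgroup of $G_x$ (see \eqref{relations} below), so it is amenable. For $h\in H$ the operator $\pi(u_h)$ is unitary, and $\beta_h(T)=\pi(u_h)^*T\pi(u_h)$ satisfies
\[\beta_h(\pi(b))=\pi(hb),\qquad b\in B_1,\]
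as one checks separately on $B$ and on $Z(D)$. Since $\pi(B_1)$ is weakly dense, $\beta$ is an action of $H$ on $\BB(\cH_\pi)$. Define
\[\mM_\pi=\{F\in\ell^\infty(G,\BB(\cH_\pi))\mid F(sh^{-1})=\beta_h(F(s))\text{ for }s\in G,\ h\in H\}.\]
Averaging $h\mapsto\beta_h(F(sh))$ against a left invariant mean on $H$ gives an idempotent $G$-map of $\ell^\infty(G,\BB(\cH_\pi))$ onto $\mM_\pi$. Hence $\mM_\pi$ is $G$-injective. So is $\mM=\prod_\pi\mM_\pi$, where $\pi$ runs through a faithful family of irreducible representations.

The formula $\kappa(b)_\pi(s)=\pi(s^{-1}b)$ defines an injective equivariant $^*$-homomorphism $B_1\to\mM$. Extend it to a $G$-map $\kappa\colon D\to\mM$. This extension is $B_1$-bimodular, and it is injective by $G$-essentiality. Fix $\pi$ and $s$, and put $h=s^{-1}gs$. Since $s^{-1}v\in Zf_hu_h$, the operator $\kappa(v)_\pi(s)$ is zero if $h\notin H$, and a scalar multiple of $\pi(u_h)$ if $h\in H$. In the latter case every $F\in\mM_\pi$ satisfies
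\[(gF)(s)=F(sh^{-1})=\pi(u_h)^*F(s)\pi(u_h).\]
Hence $\kappa(v)(gF)=F\kappa(v)$ for all $F\in\mM$. Taking $F=\kappa(d)$ gives $\kappa(v(gd)-dv)=0$ for all $d\in D$, so $v\in M_g(D)$.
\end{proof}

\section{The intersection property and the inner part of the action}

An element $b\lambda_g$ of $B\rtimes_r G$ commutes with $B$ if and only if $b\in M_g(B)$. The elements $c_g=u_g\lambda_g$ therefore commute with $B$, and they satisfy $c_g^*\in Zc_{g^{-1}}$ and
\begin{equation}\label{relations}
c_gc_g^*=c_g^*c_g=p_g,\qquad c_gc_h=\sigma(g,h)c_{gh},\qquad\lambda_sc_g\lambda_s^*=\nu(s,g)c_{sgs^{-1}}
\end{equation}
for unique $\sigma(g,h)\in Zp_{gh}$ and $\nu(s,g)\in Zp_{sgs^{-1}}$. In particular $p_{g^{-1}}=p_g$ and $|\sigma(g,h)|=p_gp_h\leq p_{gh}$. For $x\in X$ it follows that
\[H_x=\{g\in G_x\mid p_g(x)=1\}\]
is an amenable group, on which $\sigma_x(g,h)=\sigma(g,h)(x)$ is a circle-valued $2$-cocycle. Define
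\[C=\clspan\,\{Zc_g\mid g\in G\},\qquad\tilde C=\clspan\,\{Z(D)f_gc_g\mid g\in G\}.\]
These are $G$-invariant $C^*$-subalgebras of $D\rtimes_r G$ that commute with $B$. Their centres contain $Z$ and $Z(D)$ respectively. As $E$ is faithful, they are the reduced $C^*$-algebras of the displayed gradings. By Theorem~\ref{centre}, both therefore depend only on the commutative $G$-$C^*$-algebra $Z$ and its elements $p_g$, $\sigma(g,h)$ and $\nu(s,g)$.

The fibre of $\tilde C$ at $x\in X$ is generated by the images of $f_gc_g$, $g\in H_x$, which form a $\sigma_x$-representation of $H_x$. The state $E(\,\cdot\,)(x)$ of the fibre vanishes on these images for $g\neq1$. So the fibre lies between the full and the reduced twisted group $C^*$-algebra of $H_x$, and these agree by amenability. The spectrum of $\tilde C$ is therefore
\[\Omega=\{(x,W)\mid x\in X,\ W\text{ an irreducible $\sigma_x$-representation of }H_x\},\]
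with $W$ taken up to unitary equivalence. We give $\Omega$ its usual hull-kernel topology. The action of $G$ is $s(x,W)=(sx,W')$, where $W'_h=\nu(s^{-1},h)(x)\,W_{s^{-1}hs}$.

Let $\mE$ be the set of $G$-maps $D\rtimes_r G\to D$ fixing $A$. By $G$-rigidity they are conditional expectations onto $D$. As in \cite[Section~6]{ks}, for $\Phi\in\mE$ we put
\[J_\Phi=\{y\in D\rtimes_r G\mid\Phi(y^*y)=0\}.\]
This closed left ideal is two-sided, because
\[\Phi((yd\lambda_g)^*yd\lambda_g)=g^{-1}(d^*\Phi(y^*y)d),\qquad d\in D,\ g\in G.\]
It meets $D$ trivially, and $\Phi$ descends to a faithful $G$-map on the quotient by $J_\Phi$. Note that $J_E=\{0\}$.

In the next two results, $(R,R_0,T)$ is any one of the triples
\[(A\rtimes_r G,\,A,\,D),\qquad(C,\,Z,\,Z(D)),\qquad(\tilde C,\,Z,\,Z(D)).\]
By Lemma~\ref{commutant}, every element of $\mE$ maps $R$ into $T$. The case of the first triple is essentially contained in \cite{bryder,ks}.

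\begin{lemma}\label{unique}
Let $\Phi\in\mE$, and let $\psi\colon R\to T$ be a $G$-map that fixes $R_0$ and vanishes on $J_\Phi\cap R$. Then $\psi$ has exactly one extension $\Psi\in\mE$, and $J_\Phi\s J_\Psi$.
\end{lemma}
\begin{proof}
Regard $\psi$ as a map on the image of $R$ in $Q=(D\rtimes_r G)/J_\Phi$. It extends to a $G$-map $Q\to D$ fixing $A$: for the first triple by $G$-injectivity, and for the other two by Proposition~\ref{extension}. Composing with the quotient map gives an extension $\Psi\in\mE$ that vanishes on $J_\Phi$, so that $J_\Phi\s J_\Psi$.

Any $\Psi\in\mE$ is $D$-bimodular. Hence it is determined by the elements $\Psi(\lambda_g)$, and $\Psi(\lambda_g)^*\in M_g(D)$. Theorem~\ref{inner} gives $\Psi(\lambda_g)=f_gp_g\Psi(\lambda_g)$, and therefore
\[\Psi(\lambda_g)=u_g^*\Psi(c_g)=u_g^*\Psi(f_gc_g).\]
In all three cases, then, $\Psi$ is determined by its restriction to $R$.
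\end{proof}

Let $\mJ=\{J_\Phi\mid\Phi\in\mE\}$, and let $\mI(R)$ be the set of $G$-invariant ideals of $R$ that meet $R_0$ trivially. Both sets are ordered by inclusion.

\begin{prop}\label{cofinal}
The map $J\mapsto J\cap R$ is an order isomorphism of $\mJ$ onto a cofinal subset of $\mI(R)$. Consequently it induces a bijection between the maximal elements of the two sets, and $\mI(R)$ contains a non-zero ideal if and only if $\mJ$ does.
\end{prop}
\begin{proof}
The map clearly preserves order and takes values in $\mI(R)$. If $J_\Phi\cap R\s J_\Psi\cap R$, then Lemma~\ref{unique} applied to $\Psi|_R$ gives $J_\Phi\s J_\Psi$.

Let $I\in\mI(R)$. Then $R_0$ embeds into $R/I$, so $G$-injectivity of $T$ yields a $G$-map $\psi\colon R\to T$ that fixes $R_0$ and vanishes on $I$. By Lemma~\ref{unique} with $\Phi=E$, it extends to some $\Psi\in\mE$, and $I\s J_\Psi\cap R$.
\end{proof}

\begin{theorem}\label{main}
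For every unital $G$-$C^*$-algebra $A$ the following are equivalent:
\begin{enumerate}[\upshape(i)]
\item The action of $G$ on $A$ has the intersection property.
\item Every non-zero $G$-invariant ideal of $C$ has non-zero intersection with $Z(I(A))$.
\item No proper closed $G$-invariant subset of $\Omega$ maps onto $X$.
\end{enumerate}
If $A$ is $G$-simple, then the maximal ideals of $A\rtimes_r G$ are in bijection with the minimal non-empty closed $G$-invariant subsets of $\Omega$. In particular, $A\rtimes_r G$ is simple if and only if $A$ is $G$-simple and $G$ acts minimally on $\Omega$.
\end{theorem}
\begin{proof}
Closed invariant subsets of $\Omega$ are the hulls of invariant ideals $I\s\tilde C$. The hull of $I$ maps onto $X$ if and only if $I\cap Z(D)=\{0\}$. By Theorem~\ref{centre}, $Z(D)$ is a $G$-essential extension of $Z$, so this happens if and only if $I\cap Z=\{0\}$. Thus (i), (ii) and (iii) say that $\mI(R)$ contains no non-zero ideal, for $R=A\rtimes_r G$, $C$ and $\tilde C$ respectively. They are equivalent by Proposition~\ref{cofinal}.

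Suppose that $A$ is $G$-simple. Then so is $D$, by $G$-essentiality. So is $Z$, since a proper ideal of a central subalgebra of $D$ generates a proper ideal of $D$. Hence $\mI(R)$ consists of all proper invariant ideals of $R$, and the remaining assertions also follow from Proposition~\ref{cofinal}.
\end{proof}

\begin{rem}
By Kawabe's theorem and Theorem~\ref{centre}, the hypothesis of \cite[Theorem~4.9]{bryder} says that all $G_x$ are trivial. By Theorem~\ref{inner}, the sufficient condition of \cite{ks}, proper outerness on $I_G(A)$, says that all $H_x$ are trivial. In both cases $\Omega=X$. For $A=\CC$, a description of the maximal ideals by boundary stabilizers is due to Brix, Bruce, Li and Scarparo \cite{bbls}.
\end{rem}

\begin{cor}\label{prime}
Let $A$ be prime, and let $N$ be the normal subgroup of elements of $G$ that are inner on $I(A)$. Let $G$ act on $C^*_r(N,\sigma)$ as in \eqref{relations}. Then the action on $A$ has the intersection property if and only if $C^*_r(N,\sigma)$ is $G$-simple.
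\end{cor}
\begin{proof}
Here $Z=\CC$, so $\sigma$ is a scalar cocycle on $N$ and $C=C^*_r(N,\sigma)$.
\end{proof}

If $A$ is simple, then $N$ consists of the elements that are inner on $A$ itself \cite{sw}. In that case Corollary~\ref{prime} characterizes simplicity of $A\rtimes_r G$ in terms of unitaries of $A$.

\section{The intersection property and irreducible representations}

We now remove the injective envelopes from the criterion. Let $G$ act on the spectrum $\hat A$ by $g\pi=\pi\circ g^{-1}$, and let $G_\pi$ be the stabilizer of $\pi\in\hat A$.

\begin{defi}
A \emph{Mackey representation} over $\pi\in\hat A$ is a covariant representation $(\tau,V)$ of $(A,G_\pi)$, induced from an amenable subgroup of $G_\pi$, such that $\tau$ is a non-zero multiple of $\pi$.
\end{defi}

These have the usual concrete form. Choose unitaries $T_g$, $g\in G_\pi$, with $T_1=1$ and $T_g\pi(a)T_g^*=\pi(ga)$. They form a projective representation, and we denote the conjugate of its cocycle by $\sigma_\pi$. The Mackey representations over $\pi$ are then the pairs $(\pi\otimes1,T\otimes W)$, where $W$ is a $\sigma_\pi$-representation of $G_\pi$ induced from an amenable subgroup.

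The next lemma joins the pure state argument of Archbold and Spielberg \cite{as} to the stabilizer argument of \cite{bkko}.

\begin{lemma}\label{induced}
Let $I\s A\rtimes_r G$ be an ideal with $I\cap A=\{0\}$. Over every $\pi\in\hat A$ there is a Mackey representation whose induction to $G$ annihilates $I$.
\end{lemma}
\begin{proof}
By Proposition~\ref{cofinal} some $\Phi\in\mE$ vanishes on $I$. Extend a vector state of $\pi$ to a pure state $\omega$ of $D$. On $Z(D)$ it is evaluation at some $x\in X$. Let $(\rho,U)$ be the GNS representation of $A\rtimes_r G$ for the state $\omega\circ\Phi$, with cyclic vector $\xi$. It annihilates $I$.

The algebra $A$ acts on $\cK_0=\overline{\rho(A)\xi}$ as $\pi$ and on $U_g\cK_0$ as $g\pi$. Hence $U_g\cK_0\perp\cK_0$ if $g\notin G_\pi$. The same holds if $g\notin G_x$, since for $a,b\in A$ we then have
\[\langle U_g\rho(a)\xi,\rho(b)\xi\rangle=\omega(b^*\Phi(\lambda_g)a)=f_g(x)\,\omega(b^*\Phi(\lambda_g)a)=0.\]
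Let $H=G_x\cap G_\pi$, which is amenable. The orthogonality relations show that $(\rho,U)$ is induced from the representation of $(A,G_\pi)$ on $\clspan\,U_{G_\pi}\cK_0$, and that this one is induced from the representation of $(A,H)$ on $\clspan\,U_H\cK_0$. Both spaces are spanned by copies of $\pi$, so they carry multiples of $\pi$.
\end{proof}

For $g\in G$ let $O_g\s\hat A$ be the interior of the fixed point set of $g$, and let $I_g$ be the ideal of $A$ with spectrum $O_g$.

\begin{lemma}\label{vanishing}
If $d\in B$ satisfies $I_gd=\{0\}$ and $da=(ga)d$ for all $a\in A$, then $d=0$.
\end{lemma}
\begin{proof}
The set $Y=O_g\cup\{\pi\mid g\pi\neq\pi\}$ is dense in $\hat A$. Extend each $\pi\in Y$ to a u.c.p.\ map $\tilde\pi\colon B\to\BB(\cH_\pi)$. The direct sum of these maps is completely isometric on $A$, and hence on $B$. If $\pi\in O_g$, then $\pi(I_g)$ acts non-degenerately and annihilates $\tilde\pi(d)$. If $g\pi\neq\pi$, then $\tilde\pi(d)$ intertwines two inequivalent irreducible representations. In both cases $\tilde\pi(d)=0$.
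\end{proof}

\begin{theorem}\label{mackey}
Let $S\s\hat A$ be any set such that $GS$ is dense. The action of $G$ on $A$ fails to have the intersection property if and only if there are a non-zero positive $a\in A$, a finite set $F\s G\setminus\{1\}$ and elements $a_g\in A$, $g\in F$, such that over every $\pi\in S$ some Mackey representation $(\tau,V)$ satisfies
\begin{equation}\label{confined}
\tau(sa)\leq\re\sum_{g\in F\cap s^{-1}G_\pi s}\tau(sa_g)V_{sgs^{-1}}\qquad\text{for all }s\in G.
\end{equation}
\end{theorem}

If $A$ is $G$-simple, then $S$ may consist of any single irreducible representation.

\begin{proof}
Let $I\s A\rtimes_r G$ be a non-zero ideal with $I\cap A=\{0\}$. Choose a positive $y\in I$ with $\|E(y)\|=1$. Then choose a finite set $F\s G\setminus\{1\}$ and a self-adjoint element $y_0=b_1+\sum_{g\in F}b_g\lambda_g$ with $\|y-y_0\|\leq\frac13$. The element $b=(b_1-\frac13)_+$ is non-zero. In any representation $(\rho,U)$ annihilating $I$, the image of $b(y_0-\frac13)b$ is at most $0$. With $a=b^3$ and $a_g=-bb_g(gb)$, this says that
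\[\rho(a)\leq\re\sum_{g\in F}\rho(a_g)U_g.\]
Apply this to the induced representation of Lemma~\ref{induced}. Conjugating by $U_s$ and compressing to the space of the Mackey representation gives \eqref{confined}.

Conversely, suppose that for each $\pi\in S$ a Mackey representation on a space $\cK_\pi$ satisfies \eqref{confined}. Let $(\rho,U)$ be the direct sum of their inductions to $G$. By induction in stages each summand is induced from an amenable subgroup, so $(\rho,U)$ is a representation of $A\rtimes_r G$. Its Hilbert space $\cH$ is the direct sum of the blocks $U_s^*\cK_\pi$, for $\pi\in S$ and $G_\pi s\in G_\pi\backslash G$. On such a block $A$ acts as a multiple of $s^{-1}\pi$, so $\rho$ is faithful.

The unitary $U_g$ permutes the blocks, and it preserves $U_s^*\cK_\pi$ exactly when $g$ fixes $s^{-1}\pi$. Let $r_g\in\rho(A)'$ be the projection onto the sum of the blocks that $U_g$ preserves. Block by block, \eqref{confined} says that
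\begin{equation}\label{blocks}
\rho(a)\leq\re\sum_{g\in F}\rho(a_g)r_gU_g.
\end{equation}
Assume that the action has the intersection property. Then $(\rho,U)$ is faithful on $A\rtimes_r G$, so $E$ extends to a u.c.p.\ map $\eta\colon\BB(\cH)\to B$, which is $A$-bimodular. For $g\in F$ the element $d=\eta(r_gU_g)$ satisfies $da'=(ga')d$ for all $a'\in A$. If $a'\in I_g$, then $\rho(a')r_g=\rho(a')$, so $a'd=E(a'\lambda_g)=0$. Hence $d=0$ by Lemma~\ref{vanishing}. Applying $\eta$ to \eqref{blocks} now gives $a\leq0$, a contradiction.
\end{proof}

\begin{cor}
If the set of $\pi\in\hat A$ for which $C^*_r(G_\pi,\sigma_\pi)$ is simple is dense, then the action has the intersection property. In particular, if $A$ is $G$-simple and one such $\pi$ exists, then $A\rtimes_r G$ is simple.
\end{cor}
\begin{proof}
Suppose that the property fails. Apply Theorem~\ref{mackey} with $S=\hat A$, and choose $\pi$ in the given set with $\pi(a)\neq0$. Write the Mackey representation over $\pi$ as $(\pi\otimes1,T\otimes W)$. Then $W$ is a representation of $C^*_r(G_\pi,\sigma_\pi)$, and it is faithful by simplicity. Slicing \eqref{confined} for $s=1$ with the canonical trace gives $\pi(a)\leq0$, a contradiction. The last assertion follows because the given set is $G$-invariant.
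\end{proof}

For minimal actions on commutative algebras this sufficient condition is known, and Bray and Kennedy \cite{bk} recently proved that in that case it is also necessary when $G$ is countable.

\section{Simplicity without uniqueness of the trace}

A \emph{pseudo-expectation} is a $G$-map $A\rtimes_r G\to I_G(A)$ fixing $A$. The action has the intersection property if and only if all pseudo-expectations are faithful \cite[Theorem~6.6]{ks}. This is the case when $E$ is the only one, a condition called the unique pseudo-expectation property in \cite[Definition~8.3]{kks}. To disprove the converse, we carry out a construction of Toeplitz type among affine spaces over $\FF_2$.

\begin{lemma}\label{affine}
There is an inverse limit $K$ of finite affine spaces over $\FF_2$, with an action of a countable, perfect, locally finite group $\Gamma$ by affine homeomorphisms, such that:
\begin{enumerate}[\upshape(i)]
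\item The action is minimal and topologically free.
\item Haar measure is not the only invariant probability measure.
\item The continuous affine functions $K\to\FF_2$ are spanned by the constants and the translates of one function $\chi$.
\end{enumerate}
\end{lemma}
\begin{proof}
We construct finite perfect groups $\Gamma_n$ that act affinely on finite affine spaces $K_n$, and faithfully on their translation vectors. Let $K_0=\FF_2$ and let $\Gamma_0$ be trivial.

Given $K_n$ and $\Gamma_n$, let $V$ be the set of non-zero translation vectors of $K_n$. Choose an alternating group $L$ of degree at least $5$ with $|V|/|L|\leq2^{-n-3}$, and put $T=L^V$. Let $K_{n+1}$ be the affine space of all maps $\eta\colon T\to K_n$ of the form
\begin{equation}\label{words}
\eta(t)=\xi+\sum_{v\in V}x_v(t_v)\,v,
\end{equation}
where $\xi\in K_n$ and each $x_v\colon L\to\FF_2$ satisfies $\sum_{l\in L}x_v(l)=1$.

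The order of $L$ is even, and this has two consequences. First, no $x_v$ is constant, so \emph{every $\eta\in K_{n+1}$ maps $T$ onto $K_n$}. Second, we may add constants to the $x_v$, changing $\xi$ accordingly, so that $x_v(1)=0$. With this normalization, $\eta$ determines $\xi$ and all $x_v$.

The group $\Gamma_n$ permutes $V$ and hence the coordinates of $T$. The perfect group $\Gamma_{n+1}=T\rtimes\Gamma_n$ acts affinely on $K_{n+1}$ by
\[(t'\eta)(t)=\eta(t'^{-1}t),\qquad(\gamma\eta)(t)=\gamma\bigl(\eta(\gamma^{-1}t)\bigr),\qquad t'\in T,\ \gamma\in\Gamma_n.\]
In terms of \eqref{words}, $\gamma$ replaces $\xi$ by $\gamma\xi$ and $x_v$ by $x_{\gamma^{-1}v}$.

Suppose that $t'\gamma$ fixes every translation vector of $K_{n+1}$. The constant maps $t\mapsto v$ show that $\gamma=1$. If $t'_v\neq1$, let $y$ be the indicator function of $\{1,l\}$ for some $l\notin\{1,t'_v\}$. Then $t'$ moves the translation vector $t\mapsto y(t_v)v$. So $t'=1$, and the inductive step is complete.

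The map $q_n\colon K_{n+1}\to K_n$ given by $q_n(\eta)=\eta(1)$ is an affine surjection, and
\begin{equation}\label{bonding}
q_n(\gamma t^{-1}\eta)=\gamma(\eta(t)),\qquad\gamma\in\Gamma_n,\ t\in T.
\end{equation}
In particular $q_n$ is $\Gamma_n$-equivariant, so $\Gamma=\bigcup_n\Gamma_n$ acts on $K=\varprojlim K_n$. Let $\chi\colon K\to K_0=\FF_2$ be the projection.

(i) Every $\eta\in K_{n+1}$ is surjective, so by \eqref{bonding} every orbit in $K$ projects onto every $K_n$. Hence the action is minimal. Now let $\gamma\in\Gamma_n\setminus\{1\}$ and $\xi\in K_n$. Choose $v\in V$ with $\gamma v\neq v$, and choose normalized functions in \eqref{words} with $x_v\neq x_{\gamma v}$. The resulting $\eta$ lies over $\xi$ and is moved by $\gamma$. As $n$ may be taken arbitrarily large, $\gamma$ fixes no non-empty open set pointwise.

(ii) Let $\eta_0=0$. Define $\eta_{n+1}$ by \eqref{words} with $\xi=\eta_n$ and with every $x_v$ the indicator function of one element of $L\setminus\{1\}$. Then $q_n(\eta_{n+1})=\eta_n$, so the sequence is a point $\eta_\infty\in K$. Moreover, $\eta_{n+1}(t)=\eta_n$ for all $t$ outside a subset of $T$ of proportion at most $|V|/|L|$.

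Let $\varepsilon_n$ be the proportion of $\gamma\in\Gamma_n$ with $\chi(\gamma\eta_\infty)=1$. Then $\varepsilon_0=0$, and $\varepsilon_{n+1}\leq\varepsilon_n+2^{-n-3}$ by \eqref{bonding}. Thus $\varepsilon_n\leq\frac14$ for all $n$. Any weak$^*$ cluster point of the measures $|\Gamma_n|^{-1}\sum_{\gamma\in\Gamma_n}\delta_{\gamma\eta_\infty}$ is $\Gamma$-invariant and gives $\chi^{-1}(1)$ mass at most $\frac14$. Haar measure gives this set mass $\frac12$.

(iii) By \eqref{bonding} and induction, the $\Gamma_n$-translates of $\chi$ separate the points of $K_n$. Together with the constants they therefore span all affine functions on $K_n$.
\end{proof}

The passage to a finitely generated group uses the wreath product embedding of P.~Hall and of B.~H. and H.~Neumann (see \cite{neumann}).

\begin{lemma}\label{fg}
There is a $2$-generated amenable group $\Lambda$ of affine homeomorphisms of $K^\ZZ$ that satisfies {\upshape(i)--(iii)} of Lemma~\ref{affine}.
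\end{lemma}
\begin{proof}
Write $\Gamma=\{\gamma_1,\gamma_2,\dots\}$. Define $f\in\Gamma^\ZZ$ by $f(2^n)=\gamma_n$ for $n\geq1$ and $f(j)=1$ elsewhere. Let $\Lambda\s\Gamma^\ZZ\rtimes\ZZ$ be generated by $f$ and the shift.

Distinct translates of $\{2^n\mid n\geq1\}$ have at most one point in common. So the commutator of two shifts of $f$ is supported in at most one position, and each $[\gamma_m,\gamma_n]$ occurs in this way in each position. As $\Gamma$ is perfect, $\Lambda$ contains the locally finite normal subgroup $\bigoplus_\ZZ\Gamma$. The quotient is metabelian, so $\Lambda$ is amenable.

Already $\bigoplus_\ZZ\Gamma$ acts minimally on $K^\ZZ$. The fixed point set of a non-trivial element of $\Gamma^\ZZ$ has empty interior by Lemma~\ref{affine}. So does that of an element involving a shift by $k\neq0$, since the $j$th coordinate of a fixed point determines its $(j+k)$th coordinate for every $j$. This proves (i). For (ii) take product measures, and for (iii) take $\chi$ in the zeroth coordinate.
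\end{proof}

\begin{theorem}\label{traces}
There are a countable amenable group $G$ and a $2$-cocycle $\zeta\colon G\times G\to\{\pm1\}$ such that $C^*_r(G,\zeta)$ is simple and has more than one tracial state. The group may be chosen to be either locally finite or $3$-generated.
\end{theorem}
\begin{proof}
Let $(\Delta,Y)$ be $(\Gamma,K)$ or $(\Lambda,K^\ZZ)$. The action is minimal and topologically free, so $Q=C(Y)\rtimes_r\Delta$ is simple \cite{as}. Composing $E$ with distinct invariant measures gives distinct tracial states on $Q$.

The unitaries $(-1)^\varphi\lambda_\delta$, with $\varphi\colon Y\to\FF_2$ continuous and affine and $\delta\in\Delta$, form a group $\tilde G$ whose linear span is dense in $Q$. Put $G=\tilde G/\{\pm1\}$ and choose representatives $w_g\in\tilde G$ with $w_1=1$. Then $w_gw_h=\zeta(g,h)w_{gh}$ for a cocycle $\zeta$ with values $\pm1$.

A non-constant affine function takes both values with Haar probability $\frac12$. So the faithful tracial state of $Q$ given by Haar measure vanishes on $w_g$ for all $g\neq1$. Its GNS representation therefore identifies $Q$ with $C^*_r(G,\zeta)$.

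Finally, $G$ has a normal elementary abelian $2$-subgroup with quotient $\Delta$, so it is amenable. It is locally finite if $\Delta=\Gamma$. If $\Delta=\Lambda$, then by (iii) it is generated by $\Lambda$ and the class of $(-1)^\chi$.
\end{proof}

\begin{cor}\label{nonunique}
There is an action of a locally finite group $G$ on a simple unital AF-algebra $A$ such that $A\rtimes_r G$ is simple and has more than one $G$-equivariant conditional expectation onto $A$. Hence the intersection property does not imply the unique pseudo-expectation property.
\end{cor}
\begin{proof}
Let $A=C^*_r(G,\zeta)$ with $G$ locally finite as in Theorem~\ref{traces}, and let $ga=w_gaw_g^*$. The unitaries $c_g=w_g^*\lambda_g$ commute with $A$ and satisfy $c_gc_h=\zeta(g,h)c_{gh}$, since $\zeta$ is real. So they generate a second copy of $A$. As $A$ is simple and nuclear, $A\rtimes_r G\cong A\otimes A$, and this algebra is simple. Under the isomorphism $\lambda_g$ corresponds to $w_g\otimes w_g$. Hence $\idd\otimes\tau$ is an equivariant conditional expectation for every tracial state $\tau$ of $A$.
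\end{proof}

\begin{rem}
Theorems~\ref{main} and~\ref{mackey} reduce the intersection property to questions about projective representations of amenable groups. They do not give a purely group-theoretic test for simplicity of $C^*_r(G,\zeta)$ when $G$ is amenable. Every general criterion has to contain that problem: by Corollary~\ref{prime}, conjugation by the regular $\bar\zeta$-representation on $\BB(\ell^2(G))$ has the intersection property exactly when $C^*_r(G,\zeta)$ is simple. Theorem~\ref{traces} shows that uniqueness of the trace is not such a test.
\end{rem}

\end{document}
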